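\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\usepackage{parskip}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\tp}{^{\intercal}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tc}{\operatorname{top}}
\newcommand{\inv}{\operatorname{inv}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
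\numberwithin{equation}{section}

\title[Random $2$-adic $L$-functions]{$2$-adic $L$-functions in the Cohen--Lenstra Universality Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the limiting distribution of the Kubota--Leopoldt $2$-adic $L$-function of a random real quadratic character. Once a power of $2$ coming from genus theory and any trivial zero are removed, it converges in law to the determinant of a large Haar-random matrix over $\Z_2[[t]]$. Its zeros therefore behave like the small eigenvalues of a Haar-random $2$-adic matrix, as in the model of Ellenberg, Jain and Venkatesh. Another consequence is that, among imaginary quadratic fields in which $2$ does not split, the odd part of the class number is equidistributed in the odd residue classes modulo every power of $2$. The results are unconditional. They come from writing the $L$-function as the determinant of a matrix that is nearly symmetric modulo $2$.
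\end{abstract}

\maketitle

\section{Introduction}

We study $2$-adic $L$-functions as random analytic functions. The question grows out of the use of $p$-adic random matrices to predict class groups. Cohen and Lenstra \cite{CL} proposed that, for odd $p$, a $p$-group $G$ occurs as the $p$-part of the class group of an imaginary quadratic field with frequency proportional to $1/|\Aut(G)|$. Friedman and Washington \cite{FW} recognized this as the limiting law of the cokernel of a Haar-random matrix. Wood \cite{Wo} showed that the Haar assumption can be greatly relaxed. Gorokhovsky \cite{Go} showed that the same law appears for \emph{$C$-symmetric} matrices, those with $M-M\tp=C$ for a fixed alternating matrix $C$, provided the rank of $C$ modulo $p$ tends to infinity.

Such matrices occur in arithmetic. The $4$-rank of a quadratic class group is read off from a matrix of Legendre symbols \cite{Re}, and quadratic reciprocity makes this R\'edei matrix $C$-symmetric. Gerth \cite{Ge} and Fouvry and Kl\"uners \cite{FK} found the distribution of the $4$-rank, and Gorokhovsky and Liu \cite{GL} did so over function fields. Smith \cite{Sm17,Sm22} proved that the whole group $2\operatorname{Cl}[2^\infty]$ of an imaginary quadratic field obeys the Cohen--Lenstra law.

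Ellenberg, Jain and Venkatesh \cite{EJV} asked much more of the random matrix: its eigenvalues should model the zeros of $p$-adic $L$-functions. For odd $p$, and imaginary quadratic fields in which $p$ does not split, they conjectured that the $\lambda$-invariant equals $n$ with probability $p^{-n}\prod_{i>n}(1-p^{-i})$. Shen and Van Peski \cite{SVP} have since computed fine statistics of these eigenvalues, and Shen \cite{Sh} has studied their universality. We know of no family of $p$-adic $L$-functions for which the model has been proved.

We prove it for quadratic characters at $p=2$. As with class groups, genus theory has to be removed first, since the $2$-adic $\lambda$-invariant is an explicit and typically large function of the ramified primes \cite{Fe,Ki}. It turns out that the right way to remove it is to look at the original Kubota--Leopoldt function $L_2(s,\chi)$ on its disc of convergence $|s|_2<2$.

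\begin{definition}
For squarefree $m>2$, let $\chi_m$ be the character of $\Q(\sqrt m)$ and let $r$ be the number of odd primes dividing $m$. The function $L_2(s,\chi_m)$ has a trivial zero at $s=0$ exactly when $m\equiv7\pmod 8$. Put
\[
\LL_m(t)=\begin{cases}2^{-r}L_2(t/2,\chi_m),& m\not\equiv7\pmod 8,\\[2pt]
2^{-r}t^{-1}L_2(t/2,\chi_m),& m\equiv7\pmod 8.\end{cases}
\]
\end{definition}

In the statements below, $m$ is uniformly random among the squarefree integers in $(2,X]$ lying in a fixed class modulo $8$, and $X\to\infty$. The same statements follow for the ordering by discriminant.

\begin{theorem}\label{thm:zeros}
The zeros of $\LL_m$ in the open unit disc of $\overline{\Q}_2$ converge in distribution. Their limit is the limit, as $n\to\infty$, of the eigenvalues in that disc of a Haar-random matrix in $M_n(\Z_2)$. In particular, the probability that $L_2(s,\chi_m)$ has exactly $\lambda$ nontrivial zeros with $|s|_2<2$ tends to
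\[
2^{-\lambda}\prod_{i>\lambda}(1-2^{-i}).
\]
\end{theorem}

Here zeros are counted with multiplicity, and convergence refers to the monic polynomial having them as its roots. We deduce Theorem~\ref{thm:zeros} from a description of the function itself, together with the module whose determinant it is. Put $R=\Z_2[[t]]$. Let $G_m$ be the Galois group of the maximal totally real pro-$2$ extension of $\Q$ unramified outside $2m$. Let it act on the Pontryagin dual $R^\vee$ as multiplication by $\chi_m\langle\cdot\rangle^{1-t/2}$, where $\langle\cdot\rangle$ is the $(1+4\Z_2)$-part of the cyclotomic character. Write $\mathfrak X_m$ for the dual of $H^1(G_m,R^\vee)$.

\begin{theorem}\label{thm:main}
We have $\LL_m\in R$. Let $H_n$ be Haar-random in $M_n(R)$. Modulo every open ideal of $R$, the law of $\LL_m$ converges to the limit of the law of $\det H_n$. If $m\not\equiv7\pmod8$, then moreover the joint law of $(2\mathfrak X_m,\LL_m)$ converges to the limit of the law of $(\coker H_n,\det H_n)$.
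\end{theorem}

A determinant carries information that the cokernel does not, namely its unit part. Setting $t=0$ thus gives a statement about the odd part of the class number.

\begin{corollary}\label{cor:class}
Suppose $m\not\equiv7\pmod 8$. Write the class number of $\Q(\sqrt{-m})$ as $|\operatorname{Cl}[2]|\cdot2^{e(m)}h'(m)$ with $h'(m)$ odd. For all $e\ge0$, $k\geq1$ and odd $b$,
\[
\PP\big[e(m)=e,\ h'(m)\equiv b\pmod{2^k}\big]\longrightarrow 2^{1-k}\cdot2^{-e}\prod_{i>e}(1-2^{-i}).
\]
\end{corollary}

The law of $e(m)$ alone is due to Smith. The equidistribution of $h'(m)$ appears to be new already modulo $4$. We prove nothing about odd $p$, and we give no rate of convergence.

The proof writes $\LL_m$ as the determinant of an $r\times r$ matrix $B_m$ over $R$. Modulo $2$ this matrix is essentially a pencil $M+\tau D$, where $M$ is the R\'edei matrix, $D$ is diagonal and $\tau$ is a coordinate on the disc. We first show that the symmetry of $M$ has no effect on the determinant of the pencil. This extends the phenomenon of \cite{Go,GL}, and our argument is modelled on their equidistribution of restricted alternating forms. We then show that the higher binary digits of $B_m$ act as fresh randomness. For this it is essential that all the $B_m$ are specializations of one matrix, built from one presentation of one Galois group, and that this presentation may be chosen at random.

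Several ingredients are borrowed. Presenting class groups and Iwasawa modules by Fox derivatives of Koch's relations is due to Morishita \cite{Mo} and Mizusawa \cite{Mi}. Passing from characters to a group ring when the $\mu$-invariant vanishes is a standard device in equivariant Iwasawa theory; see \cite{BG}. The use of boxes of primes, and of iterated differences governed by Chebotarev's theorem, is due to Smith; see also \cite{KP}. We do not use Smith's theorems.

Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:background} collects what we need about random determinants and $L$-functions. The matrix $B_m$ is constructed in Section~\ref{sec:reduction}. In Section~\ref{sec:boxes} we sort the integers $m$ into boxes. Section~\ref{sec:pencil} treats $B_m$ modulo $2$, and Section~\ref{sec:digits} treats its higher digits and finishes the proofs. Section~\ref{sec:examples} gives three applications.

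\section{Notation and Terminology}\label{sec:notation}

Probability and expectation are written $\PP$ and $\E$, and $[n]=\{1,\dots,n\}$. A vector $v$ has coordinates $v(j)$. The standard basis vectors are $e_j$, and $\one$ is their sum. The cokernel of a matrix is the quotient by its row span.

Throughout, $s=t/2$ and $\tau=(5^{1-s}-1)/2$. Since $2^n/n!\in2\Z_2$ for $n\ge1$, the element $\tau-2$ is $t$ times a unit of $R$. Hence $R=\Z_2[[\tau]]$. We fix $K\ge2$ and put
\[
R_K=R/(2^K,\tau^K),\qquad \bar R=\F_2[\tau]/(\tau^K).
\]
The map $\tc\colon\bar R\to\F_2$ extracts the coefficient of $\tau^{K-1}$, and is applied to vectors coordinatewise. Every linear form on $\bar R$ is $z\mapsto\tc(\alpha z)$ for a unique $\alpha\in\bar R$.

We write $[a/p]\in\F_2$ for the additive Legendre symbol, and $Y=\log\log X$. Implied constants may depend on $K$, and $o(1)$ refers to $X\to\infty$. Distances between laws are total variation distances.

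\section{Background on Random Determinants and $2$-adic $L$-functions}\label{sec:background}

Let $B$ be a square matrix over $R_K$ or $\bar R$ with a nonempty invertible submatrix $A$, in rows $I$ and columns $I'$. Let $A^+$ be the matrix of the same size as $B$ which is $A^{-1}$ in rows $I'$ and columns $I$, and zero elsewhere. For $a\notin I$ and $b\notin I'$ put
\[
\hat u_a\tp=e_a\tp(1-BA^+),\qquad \hat v_b=(1-A^+B)e_b,\qquad S_{ab}=\hat u_a\tp B\hat v_b.
\]
Then $\hat u_a\tp B$ vanishes on $I'$, and $B\hat v_b$ vanishes on $I$. The matrix $S$ is the Schur complement, so $\coker B\cong\coker S$ and $\det B=\pm\det A\det S$. If $B$ is replaced by $B+2^kZ$ with $k\ge1$, then modulo $2^{k+1}$
\begin{equation}\label{eq:variation}
S_{ab}\ \text{increases by }2^k\hat u_a\tp Z\hat v_b,\qquad \det A\ \text{is multiplied by }1+2^k\operatorname{tr}(A^+Z).
\end{equation}

For a nonempty square matrix $\bar B$ over $\bar R$, let $\nu(\bar B)$ be the law of $(\coker B,\det B)$ when $B$ is a uniformly random lift of $\bar B$ to $R_K$. Call two such matrices \emph{equivalent} if they are related by multiplications by matrices of determinant $1$ and by moves $\bar B\leftrightarrow\bar B\oplus(1)$. By block elimination, $\bar B$ is equivalent to $(\det\bar A)\oplus\bar S$. For a unit $z$, the matrix $(z)\oplus\bar B$ is equivalent to $\bar B$ with one row multiplied by $z$.

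\begin{lemma}\label{lem:nu}
\begin{enumerate}
\item $\nu(\bar B)$ is the law of $(\coker S,z\det S)$, where $(S,z)$ is a uniformly random lift of $(\bar S,\det\bar A)$.
\item $\nu(\bar B)$ depends only on the equivalence class of $\bar B$.
\item The law of $(\coker H_n,\det H_n)$ over $R_K$ has a limit $\nu_K$ as $n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a uniform lift $B$, the Schur complement is a uniform lift of $\bar S$ given the other three blocks. Multiplying a row by an element of $1+2R_K$ preserves the law of $B$, so $\pm\det A$ is a uniform lift of $\det\bar A$. This proves (1). The same row scaling and (1) give $\nu(\bar B\oplus(1))=\nu(\bar B)$. Matrices of determinant $1$ lift, so (2) follows.

For (3), condition on the reduction of $H_n$ modulo the maximal ideal $\mathfrak m$, of corank $\rho<n$. The pair then has the law of $(\coker S,z\det S)$, with $S$ uniform in $M_\rho(\mathfrak m)$ and $z$ an independent uniform unit. The law of the corank $\rho$ converges.
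\end{proof}

This description shows that the limit of $\det H_n$ almost surely lies outside $2R$. Such a series is a unit times a distinguished polynomial, which depends continuously on the ideal that the series generates.

\begin{lemma}\label{lem:eigen}
If $A_n$ is Haar-random in $M_n(\Z_2)$, the distinguished polynomials of $\det(A_n-t)$ and of $\det H_n$ have the same limiting law. The degree equals $\lambda$ with limiting probability $2^{-\lambda}\prod_{i>\lambda}(1-2^{-i})$.
\end{lemma}

\begin{proof}
Let $V$ be a finite $R_K$-module. Surjections from $\coker(A_n-t)$ to $V$ correspond to tuples $g\in V^n$ that generate $V$ and satisfy $A_ng=tg$. Such a tuple must generate $V$ as a group, and each tuple which does so satisfies the equation with probability $|V|^{-n}$. The expected number of surjections therefore tends to $1$. The same is clearly true for $H_n$.

By Sawin and Wood \cite{SW}, random finite modules over a finite ring whose moments all tend to $1$ converge to a law depending only on the ring; compare \cite{CY}. The determinant generates the Fitting ideal of the cokernel, so the first claim follows by letting $K$ vary. The second is the computation in \cite{EJV}.
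\end{proof}

We turn to $L$-functions. Let $\mathcal S$ be a finite set of odd primes. Let $\Delta$ be the Galois group of $\Q(\sqrt p:p\in\mathcal S)$, with basis $\delta_p$ dual to the $\sqrt p$. Let $\Q_\infty$ be the cyclotomic $\Z_2$-extension, and let $\gamma$ be the generator of its Galois group with $\langle\gamma\rangle=5$. The completed group ring of $\Delta\times\Gal(\Q_\infty/\Q)$ is $\Lambda=\Z_2[\Delta][[T]]$, with $\gamma=1+T$. The characters of $\Delta$ are the $\chi_d$ with $d\mid\prod_{p\in\mathcal S}p$. Define $a_p\in\Z_2\setminus\{0\}$ by $5^{a_p}=\pm p$.

\begin{theorem}\label{thm:iwasawa}
For odd squarefree $d\ge1$ there is $\mathcal G_d\in T^{-1}\Z_2[[T]]$ with
\[
L_2(s,\chi_{2^\eta d})=\mathcal G_d\big((-1)^\eta5^{1-s}-1\big)\qquad(\eta=0,1),
\]
and the following hold.
\begin{enumerate}
\item There is $\theta\in\Lambda$ such that, for each character $\chi_d$ of $\Delta$,
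\[
\chi_d(\theta)=\tfrac12T\mathcal G_d\prod_{p\in\mathcal S,\ p\nmid d}\big(1-p^{-1}\chi_d(p)(1+T)^{a_p}\big).
\]
\item $\frac12T\mathcal G_1$ is a unit of $\Z_2[[T]]$.
\item Let $d>1$. Take the Galois group of the maximal abelian pro-$2$ extension of $\Q_\infty(\sqrt d)$ unramified outside $2\infty$, tensor it with $\Q_2$, and let $V_d$ be the $\chi_d$-part. The characteristic polynomial of $\gamma-1$ on $V_d$ generates the ideal $(\mathcal G_d)$ of $\Z_2[[T]][1/2]$.
\end{enumerate}
\end{theorem}

Part (1) is the construction of $L_2$ from the Bernoulli measure \cite[Chapter 12]{Wa}, \cite{DR}, regularized by the element which is $5$ at $2$ and $1$ at the odd primes. The factor $\frac12$ is allowed because the measure is even and we push it forward to a totally real quotient. Part (2) follows from (1) with $\mathcal S=\emptyset$, since $L_2(s,\chi_1)$ has residue $\frac12$ at $s=1$. Part (3) is the main conjecture over $\Q$ at the prime $2$, proved by Wiles \cite{Wi} and also by Greither \cite{Gr}.

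\section{Reduction to a R\'edei Matrix over $\Z_2[[t]]$}\label{sec:reduction}

From now on $\mathcal S$ is the set of odd primes up to $X$. Let $G$ be the Galois group of the maximal totally real pro-$2$ extension of $\Q$ unramified outside $\mathcal S\cup\{2\}$. Lift $\gamma$ to an element of $G$ fixing every $\sqrt p$ with $p\in\mathcal S$.

For each $p\in\mathcal S$ choose a place above $p$, a generator $x_p$ of its inertia group, and an arithmetic Frobenius element $\sigma_p$. The elements $\gamma,x_p$ are dual to $\sqrt2,\sqrt p$, so they generate $G$ minimally. Write $G=F/N$ with $F$ the free pro-$2$ group on these symbols, and choose lifts $y_p\in F$ of the $\sigma_p$. We call the collection of these choices a \emph{marking}. Put
\[
\varrho_p=y_px_py_p^{-1}x_p^{-p}\in N.
\]
The maximal pro-$2$ quotient of the absolute Galois group of $\Q_2$ has three generators and one relator. Lift its map to $G$ to a map from the free group of rank three to $F$, and let $\varrho_2\in N$ be the image of the relator. The next lemma is a case of Koch's presentation \cite[Chapter 11]{Ko}.

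\begin{lemma}\label{lem:koch}
The $\varrho_p$ with $p\in\mathcal S$ generate $N$ as a closed normal subgroup, and $\varrho_2\equiv\prod_{p\in\mathcal S}\varrho_p$ modulo $N^2[N,F]$.
\end{lemma}

\begin{proof}
The group $N/N^2[N,F]$ is dual to $H^2(G,\F_2)$. For $p\in\mathcal S\cup\{2\}$, the element $\varrho_p$ corresponds to the local invariant $\inv_p$. A class inflated from $G$ has invariant zero at all other places, so the second claim is the reciprocity law for the Brauer group.

Suppose $\inv_p$ kills a class for every $p\in\mathcal S$. The class then dies in the Brauer group, so the absolute Galois group of $\Q$ lifts to the corresponding central extension of $G$. After a quadratic twist, the lift is totally real and unramified outside $\mathcal S\cup\{2\}$. It then factors through $G$ and splits the extension. Thus the $\varrho_p$ span $N/N^2[N,F]$, which gives the first claim.
\end{proof}

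Each $y\in F$ has a Magnus expansion $y=\sum\mu(g_1\cdots g_n;y)(g_1-1)\cdots(g_n-1)$, summed over words in the generators, with coefficients in $\Z_2$. Let $\Psi\colon F\to\Lambda^\times$ send $x_p$ to $\delta_p$ and $\gamma$ to $1+T$. The Fox derivatives of $y$, evaluated in $\Lambda$, are
\begin{equation}\label{eq:fox}
\partial_gy=\sum_{n\ge0}\ \sum_{g_1,\dots,g_n}\mu(g_1\cdots g_ng;y)\prod_{i=1}^n(\Psi(g_i)-1).
\end{equation}
They satisfy $\Psi(y)-1=\sum_g(\Psi(g)-1)\partial_gy$. The product rule gives
\begin{equation}\label{eq:row}
\partial\varrho_p=(1-\delta_p)\partial y_p+\big(\Psi(y_p)-1-\delta_p-\dots-\delta_p^{p-1}\big)\partial x_p.
\end{equation}
Let $\mathcal M=(\partial_{x_{p'}}\varrho_p)_{p,p'\in\mathcal S}$. Let $\mathcal M_d$ be the submatrix of $\chi_d(\mathcal M)$ whose rows and columns are the primes dividing $d$. The point of the next result is that a single unit serves for every $d$.

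\begin{proposition}\label{prop:unit}
There is $\Upsilon\in\Lambda^\times$ such that $\frac12T\mathcal G_d=\chi_d(\Upsilon)\det\mathcal M_d$ for every character $\chi_d$ of $\Delta$.
\end{proposition}

\begin{proof}
If $p\nmid d$, then by \eqref{eq:row} the row $p$ of $\chi_d(\mathcal M)$ vanishes off the diagonal. Hence
\begin{equation}\label{eq:euler}
\chi_d(\det\mathcal M)=\det\mathcal M_d\prod_{p\nmid d}\big(\chi_d(p)(1+T)^{a_p}-p\big).
\end{equation}
In particular, $\det\mathcal M$ reduces to $\prod_p((1+T)^{a_p}-1)\ne0$ modulo the maximal ideal of the local ring $\Z_2[\Delta]$.

Let $d>1$. By Lemma~\ref{lem:koch}, the group $G_d$ has generators $\gamma,x_p$ and relators $\varrho_p$ for $p\mid d$, with the other generators set to $1$. Its Alexander module $\mathcal A$ for the character $\chi_d\Psi$ has generators $d\gamma,dx_p$ and relations given by \eqref{eq:row}. After inverting $2$, the Crowell exact sequence \cite[Chapter 9]{Mo} reads
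\[
0\longrightarrow V\longrightarrow\mathcal A[1/2]\longrightarrow\Z_2[[T]][1/2]\longrightarrow0,\qquad dg\longmapsto\chi_d\Psi(g)-1.
\]
Here $V$ is defined like $V_d$, but for real extensions in which the primes dividing $d$ may ramify. Inertia at such a prime is generated by conjugates of $x_p^2$, and $d(x_p^2)=0$. Complex conjugations generate a subgroup killed by $2$. So $V=V_d$.

Dividing by $d\gamma$ shows that $\coker(\mathcal M_d)[1/2]$ is an extension of $\Z_2[[T]][1/2]/(T)$ by $V_d$. By Theorem~\ref{thm:iwasawa}(3), $\det\mathcal M_d$ and $T\mathcal G_d$ are associates in $\Z_2[[T]][1/2]$. By part (2), this is also true for $d=1$. Therefore $\chi_d(\det\mathcal M)$ divides $\chi_d(\theta)$ in $\Z_2[[T]][1/2]$. As it is not divisible by $2$, it divides $\chi_d(\theta)$ in $\Z_2[[T]]$.

Apply Weierstrass division over $\Z_2[\Delta]$ to write $\theta=\Upsilon_0\det\mathcal M+P$. Uniqueness of division over $\Z_2$ gives $\chi_d(P)=0$ for every $d$, so $P=0$. The case $d=1$ shows that $\Upsilon_0$ is a unit. The unit $\frac{1-p}2-\frac{1+p}2\delta_p$ takes the value $-p$ at $\delta_p=1$ and the value $1$ at $\delta_p=-1$. Multiplying $\Upsilon_0$ by all these units and cancelling the Euler factors in \eqref{eq:euler} gives $\Upsilon$.
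\end{proof}

Now let $m=2^\eta d\le X$ with $d=p_1\cdots p_r$ and $3\le p_1<\dots<p_r$. We \emph{specialize at $m$} by the map $\Lambda\to R$ which is $\chi_d$ on $\Delta$ and sends $T$ to
\[
2\tau':=(-1)^\eta5^{1-s}-1.
\]
Note that $\tau'\equiv\eta+\tau\pmod2$, and that every $\Psi(g)-1$ specializes into $2R$. Define an $r\times r$ matrix over $R$ by specializing
\begin{equation}\label{eq:B0}
B^0_{j1}=\partial_\gamma y_{p_j},\qquad B^0_{jl}=\partial_{x_{p_l}}y_{p_j}+1_{j=l}\,\frac{\Psi(y_{p_j})-1}2\quad(l\ge2).
\end{equation}
The second formula, used for all $l$, describes the specialization of $\frac12\mathcal M_d$. Row $j$ of that matrix has sum $\tau'\partial_\gamma y_{p_j}$, so its determinant is $\tau'\det B^0$. Proposition~\ref{prop:unit} gives
\begin{equation}\label{eq:Ldet}
2^{-r}L_2(s,\chi_m)=\Upsilon\det B^0 .
\end{equation}

If $m\not\equiv7\pmod8$, let $B_m$ be $B^0$ with its first row multiplied by $\Upsilon$.

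Suppose $m\equiv7\pmod 8$. By Lemma~\ref{lem:koch} we have $\partial\varrho_2=\sum_{p\in\mathcal S}c_p\,\partial\varrho_p$ for some units $c_p\in\Lambda$, which do not depend on $m$. At $t=0$, the specialization of $\Psi$ restricts to the cyclotomic character on the decomposition group at $2$. Kummer theory shows that $H^1(\Q_2,\Z_2(1))$ surjects onto $H^1(\Q_2,\F_2)$. So a crossed homomorphism to $\Z_2(1)$ can take arbitrary values on the three local generators, and $\partial\varrho_2$ specializes to zero at $t=0$.

Let $c\in(\Z_2^\times)^r$ be the value of $(c_{p_j})_j$ at $t=0$. We have shown that $c\tp B^0$ is divisible by $t$, and hence by $\tau-2$. In this case, let $B_m$ be $B^0$ with its first row replaced by
\[
\Upsilon\,c(1)^{-1}\,c\tp B^0/(\tau-2).
\]

To describe $B_m$ modulo $2$, put $\beta(j)=[2/p_j]$, $\epsilon(j)=[-1/p_j]$ and $D=\diag(\beta)$. The \emph{R\'edei matrix} $M$ over $\F_2$ has $M_{jl}=[p_l/p_j]$ for $j\neq l$, and its rows sum to zero. It is $C$-symmetric:
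\[
M+M\tp=C:=\epsilon\epsilon\tp+\diag(\epsilon).
\]

\begin{proposition}\label{prop:B}
If $m\not\equiv7\pmod8$, then $\det B_m=\LL_m$ and $\coker B_m\cong2\mathfrak X_m$. Modulo $2$, the matrix $B_m$ is $M+(\eta+\tau)D$ with its first column replaced by $\beta$.

If $m\equiv7\pmod8$, then $\det B_m=\LL_m\cdot t/(\tau-2)$. The same description modulo $2$ holds, except that the first row is $(0,\beta(2),\dots,\beta(r))$.
\end{proposition}

\begin{proof}
The determinants are given by \eqref{eq:Ldet}. The module $\mathfrak X_m$ is the kernel of the map $\mathcal A\otimes R\to R$ sending $dg$ to $\Psi(g)-1$. This map has image $2R$ and sends $dx_{p_1}$ to $-2$. So $\mathfrak X_m\cong(\mathcal A\otimes R)/R\,dx_{p_1}=\coker(2B^0)$, and $2\mathfrak X_m\cong\coker B^0$.

Modulo $2$, the derivative $\partial_gy_p$ is the exponent sum of $g$ in $y_p$. This records the action of $\sigma_p$ on the square root dual to $g$. The row sums computed above determine the diagonal, and units of $\Lambda$ specialize to $1$ modulo $2$. Finally, if $m\equiv7\pmod8$, then $\one\tp M=0$ and $\one\tp\beta=0$. Hence $c\tp B^0\equiv\tau(0,\beta(2),\dots,\beta(r))\pmod 2$.
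\end{proof}

\section{Boxes and Legendre Symbols}\label{sec:boxes}

Call an odd prime $p$ \emph{small} if $\log\log p\le Y^{1/3}$, and \emph{large} otherwise. Divide the range of large primes into intervals $(z,(1+Y^{-2})z]$. An interval is \emph{low} if $\log\log p\in[0.1Y,0.2Y]$ on it, and \emph{high} if $\log\log p\in[0.7Y,0.8Y]$ on it. By the prime number theorem for progressions, each interval contains $\gg z/(Y^2\log z)$ primes in each odd class modulo $8$.

\begin{definition}
A \emph{box} is a set of integers $2^\eta p_1\cdots p_r$ of the following form. The exponent $\eta$ and the small primes $p_1<\dots<p_{r_0}$ are fixed. For $r_0<j\le r$, the prime $p_j$ runs over one odd class modulo $8$ in one interval, and these intervals are distinct and increasing.

We call the indices $j$ \emph{slots}, and speak of small, large, low and high slots. Dividing the low slots and the high slots according to their class modulo $8$ gives eight \emph{test sets}. A box is \emph{admissible} if it lies in $[1,X]$, if $1\le r_0\le2Y^{1/3}$ and $r\le2Y$, and if every test set has at least $Y/50$ elements.
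\end{definition}

The vectors $\beta$ and $\epsilon$ and the class of $m$ modulo $8$ are constant on a box. Put $w=\lfloor Y^{0.9}\rfloor$. We shall need the following condition on $m$.
\begin{itemize}
\item[$(*)$] For every divisor $a>1$ of $m$ composed of small primes, more than $w$ large primes $p\mid m$ satisfy $p\equiv1\pmod8$ and $[a/p]=1$.
\end{itemize}

\begin{lemma}\label{lem:boxes}
All but $o(X)$ squarefree $m\le X$ lie in an admissible box and satisfy $(*)$.
\end{lemma}

\begin{proof}
The conditions on numbers of prime factors follow from the Tur\'an--Kubilius inequality. The proportion of $m$ with two prime factors in one interval is at most $\sum_I(\sum_{p\in I}1/p)^2\ll Ye^{-Y^{1/3}}$. If $r\le 2Y$ and the box of $m$ is not contained in $[1,X]$, then $m\ge X(1+Y^{-2})^{-2Y}$. This happens for $o(X)$ integers.

For $(*)$, we may assume that $a$ has at most $2Y^{1/3}$ prime factors, so that $\log\log8a\ll Y^{1/3}$. A nonprincipal real character $\chi$ modulo $8a$ satisfies
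\[
\sum_{p\le X}\chi(p)/p=\log L(1+1/\log X,\chi)+O(1)\le\log\log8a+O(1).
\]
Let $\mathcal P_a$ be the set of large primes $p\le X/a$ with $p\equiv1\pmod8$ and $[a/p]=1$. Expanding these conditions in characters gives $\sum_{p\in\mathcal P_a}1/p\ge Y/9$.

For multiplicative $0\le f\le1$ we have $\sum_{n\le x}f(n)\ll x\exp(\sum_{p\le x}(f(p)-1)/p)$ by \cite{HR}. Take $f(p)=\frac12$ on $\mathcal P_a$ and $f(p)=1$ elsewhere. It follows that $\ll2^we^{-Y/18}X/a$ multiples of $a$ up to $X$ have at most $w$ prime factors in $\mathcal P_a$. As $\sum_a1/a\ll e^{Y^{1/3}}$, the total is $o(X)$.
\end{proof}

In the rest of the proof, $m$ is uniformly random in a fixed admissible box, and all estimates are uniform in the box. Let $\mathcal W$ be the group of symmetric $r\times r$ matrices over $\F_2$ which have zero row sums and are supported on pairs of large slots. The coset $M+\mathcal W$ records exactly the Legendre symbols involving a small prime. In particular, it determines whether $(*)$ holds.

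\begin{lemma}\label{lem:redei}
Adding to $M$ an independent uniformly random element of $\mathcal W$ changes its law by $o(1)$.
\end{lemma}

\begin{proof}
The indicator of a coset is a product of functions of single primes. Multiply it by a nonempty product of symbols $(p_l/p_j)$ over pairs of large slots $j<l$. Fix all the primes except one such pair. What remains is a bilinear sum with bounded coefficients. By \cite[Lemma 4]{HB}, for odd $a\in(z,2z]$ and odd $b\in(z',2z']$,
\[
\sum_{a,b}f(a)f'(b)\Big(\frac ab\Big)\ll zz'\min(z,z')^{-1/32}\qquad(|f|,|f'|\le1).
\]
The average over the box is thus $\ll(\log X)^3\exp(-e^{Y^{1/3}}/32)$. There are only $2^{O(Y^2)}$ cosets and products, so Fourier inversion finishes the proof.
\end{proof}

\section{Nearly-Symmetric Pencils over $\F_2$}\label{sec:pencil}

In this section $M$ is uniformly random in a coset of $\mathcal W$ for which $(*)$ holds. We write $\bar B$ for the matrix over $\bar R$ attached to $M$ by Proposition~\ref{prop:B}.

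\begin{lemma}\label{lem:pivot}
Suppose $\one,z_1,\dots,z_n\in\F_2^r$ are linearly independent on the large slots. Then there are $n+1$ large slots such that, as $j$ runs over the other large slots, the bits $(Mz_i)(j)$ are independent and uniform.
\end{lemma}

\begin{proof}
Choose large slots $l_0,\dots,l_n$ on which the given vectors remain independent. We have $(Mz_i)(j)=\sum_{l\ne j}M_{jl}(z_i(l)+z_i(j))$. For every other large $j$, the $n+1$ vectors $(z_i(l_h)+z_i(j))_{i\le n}$ span $\F_2^n$. Now condition on everything except the independent bits $M_{jl_h}$.
\end{proof}

\begin{definition}
For $J\subset[r]$, let $V_J$ be the module of $v\in\bar R^r$ with $\bar Bv$ supported on $J$. Let $U_J$ be the module of $u\in\bar R^r$ with $u\tp\bar B$ supported on $J\setminus\{1\}$.

A vector $z$ over $\F_2$ is \emph{balanced} if the mean of $(-1)^{z(j)}$ on each test set is at most $Y^{-0.02}$ in absolute value. We call $M$ \emph{generic} if $\bar B$ has corank at most $Y^{0.35}$ modulo $\tau$, and $\tc(v+u)$ is balanced whenever $|J|\le w$ and $0\ne(v,u)\in V_J\oplus U_J$.
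\end{definition}

The second requirement says in particular that the left and right approximate kernels are unrelated. This is where the large rank of $C$ is used.

\begin{proposition}\label{prop:generic}
The matrix $M$ is generic with probability $1-o(1)$.
\end{proposition}

\begin{proof}
Let $(v,u)\in V_J\oplus U_J$ with $|J|\le w$. Write $v=\tau^{K-a}\sum_{i<a}v_i\tau^i$ and $u=\tau^{K-b}\sum_{i<b}u_i\tau^i$, where $v_0\ne0$ if $a>0$ and $u_0\neq0$ if $b>0$. Call $a+b$ the \emph{length} of the pair. Vectors with negative index are zero.

Let $v_i^\circ$ be $v_i$ with its first coordinate set to zero. Define $u_i^\circ$ in the same way if $m\equiv7\pmod8$, and put $u_i^\circ=u_i$ otherwise. At every large slot outside $J$ we have
\begin{equation}\label{eq:chain}
\begin{aligned}
(M+\eta D)v_i^\circ&=Dv_{i-1}^\circ+v_i(1)\beta,\\
(M+\eta D)u_i^\circ&=Du_{i-1}^\circ+Cu_i^\circ+(u_i-u_i^\circ)(1)\beta.
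\end{aligned}
\end{equation}

We first show that a pair of length $1$ cannot be constant on the large slots. Otherwise its one vector, $v_0^\circ$ or $u_0^\circ$, is a multiple of $\one$ plus a vector $z$ supported on small slots. At large slots of class $1$ modulo $8$ outside $J$, equation \eqref{eq:chain} says that $Mz=0$. So $z=0$ by $(*)$. If the vector is zero, then \eqref{eq:chain} makes $\beta$ vanish at the large slots outside $J$, which is false.

The remaining possibility is that $m\not\equiv7\pmod8$ and $u_0=\one$. Then $(1+\one\tp\epsilon)\epsilon+\eta\beta$ vanishes at the large slots outside $J$, so $m\equiv3\pmod4$. The condition on the first column gives $\one\tp\beta=0$, so $m\equiv7\pmod8$. This is a contradiction.

It follows from Lemma~\ref{lem:pivot} that the expected number of nonzero kernel vectors of $\bar B$ modulo $\tau$ is at most $2^{r_0+2}$. Markov's inequality gives the bound on the corank.

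Let $\mathcal F$ be the space of functions on the large slots spanned by $\beta$, $\epsilon$ and the columns of $M$ at small slots. It depends only on the coset of $M$. Call a nonzero pair $(v,u)$ \emph{bad} if $\tc(v+u)+f$ is unbalanced for some $f\in\mathcal F$. We claim that, for a bad pair of minimal length, the vectors $\one,v_i^\circ,u_i^\circ$ are independent on the large slots.

A dependence would give $\alpha,\alpha'\in\bar R$ with $(\alpha v,\alpha'u)\ne0$ and $\tc(\alpha v+\alpha'u)$ constant on the large slots. That pair is bad and no longer than $(v,u)$, so we may replace $(v,u)$ by it. Thus $z=v^\circ_{a-1}+u^\circ_{b-1}$ is constant on the large slots, and $a+b\ge2$ by the above. On the large slots, $(M+\eta D)z$ lies in $\mathcal F$. By \eqref{eq:chain}, the vector
\[
D(v_{a-2}+u_{b-2})+\diag(\epsilon)u_{b-1}
\]
agrees with an element of $\mathcal F$ at the large slots outside $J$. If $a,b\ge1$, look at the slots of class $7$, where $\beta=0$ and $\epsilon=1$. We see that $(0,u)$ is a shorter bad pair. If $ab=0$, look at the slots of class $5$, where $\beta=1$ and $\epsilon=0$. We see that $(\tau v,\tau u)$ is a shorter bad pair. This proves the claim.

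Finally, we bound the expected number of bad pairs with this independence property. There are at most $(r+1)^w$ sets $J$, and $|\mathcal F|\le2^{r_0+2}$. For given $f$, Hoeffding's inequality shows that $\tc(v+u)+f$ is unbalanced for at most $16\cdot2^{r(a+b)}\exp(-Y^{0.96}/100)$ tuples $(v_i,u_i)$. By Lemma~\ref{lem:pivot}, an independent tuple satisfies \eqref{eq:chain} with probability at most $2^{-(a+b)(r-r_0-w-2K-1)}$. The expected number is therefore at most $\exp(O(Y^{0.9}\log Y)-Y^{0.96}/100)=o(1)$.
\end{proof}

For each generic $M$, fix a maximal invertible submatrix $\bar A$ of $\bar B$, in rows $I$ and columns $I'$, with $1\in I'$. This is possible because the first column is nonzero modulo $\tau$. The Schur complement $\bar S$ vanishes modulo $\tau$ and has size $\rho\le Y^{0.35}$.

We use the notation $A^+,\hat u_a,\hat v_b$ of Section~\ref{sec:background} for $\bar B$. Suppose $J$ contains the complements of $I$ and $I'$. Then $\hat v_b\in V_J$ and $\hat u_a\in U_J$. For $z$ supported on $J$ we also have $A^+z\in V_J$, and $(A^+)\tp z\in U_J$ if $z(1)=0$.

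\begin{proposition}\label{prop:mod2}
The average of $\nu(\bar B)$ over $M$ is within $o(1)$ of $\nu_K$.
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the space of vectors of even weight supported on the large slots. Let $\Xi$ have $n=\lceil Y^{0.4}\rceil$ independent uniform columns $\xi_i\in\mathcal E$. Since $\Xi\Xi\tp\in\mathcal W$, the matrices $\bar B$ and $\bar B+\Xi\Xi\tp$ have the same law. So we may fix a generic $M$ and average $\nu(\bar B+\Xi\Xi\tp)$ over $\Xi$.

Take Schur complements in $\left(\begin{smallmatrix}\bar B&\Xi\\\Xi\tp&1\end{smallmatrix}\right)$ in two ways. This shows that $\bar B+\Xi\Xi\tp$ is equivalent to
\begin{equation}\label{eq:bordered}
(\det\bar A)\oplus\begin{pmatrix}\bar S&\hat u\tp\Xi\\\Xi\tp\hat v&1+\Xi\tp A^+\Xi\end{pmatrix},
\end{equation}
where $\hat u$ and $\hat v$ have columns $\hat u_a$ and $\hat v_b$. We claim that the three blocks involving $\Xi$ are jointly within $o(1)$ of uniform over $\bar R$.

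A nontrivial character of these blocks has the form $\pm(-1)^{\varphi(\Xi)}$, with $\varphi$ of degree at most $2$. Suppose it does not involve the last block. Then $\varphi$ is linear, and its coefficient vector in some $\xi_i$ is $\tc(v+u)$ for a nonzero pair. This vector is balanced, hence nonconstant on the large slots, and the character has mean zero.

Otherwise, the polarization of $\varphi$ restricts on some pair of columns, possibly equal, to
\[
(\xi,\xi')\longmapsto\xi\tp\tc\big(\alpha A^+\xi'+\alpha'(A^+)\tp\xi'\big),\qquad(\alpha,\alpha')\ne0.
\]
Fix $\lfloor w/2\rfloor$ large slots in $I\cap I'$. For nonzero $\xi'\in\mathcal E$ supported on them, the pair $(\alpha A^+\xi',\alpha'(A^+)\tp\xi')$ is nonzero. By genericity, the resulting form in $\xi\in\mathcal E$ is nonzero. The polarization therefore has rank at least $w/2-2$, and the character has mean $O(2^{-w/4})$. There are $2^{O(Y^{0.8})}$ characters, so the claim follows.

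Now take the three blocks to be exactly uniform. With probability $1-O(2^{\rho-n})$, both off-diagonal blocks have rank $\rho$ modulo $\tau$. Invertible operations on the last $n$ rows and columns, depending only on those two blocks, bring the second summand of \eqref{eq:bordered} to the form
\[
\begin{pmatrix}\bar S&1&0\\1&W_{11}&W_{12}\\0&W_{21}&W_{22}\end{pmatrix}
\]
with the $W_{ij}$ uniform. The upper left $2\rho\times2\rho$ block is invertible, because $\bar S\equiv0\pmod\tau$. Its Schur complement is a translate of $W_{22}$. So \eqref{eq:bordered} is equivalent to a uniform matrix of size $n-\rho$ with one row multiplied by an independent unit. That matrix is again uniform, and Lemma~\ref{lem:nu} completes the proof.
\end{proof}

\section{Computing the Higher Digits}\label{sec:digits}

We return to a random $m$ in an admissible box. It remains to show that, as far as the cokernel and determinant can tell, $B_m$ is a uniformly random lift of $\bar B$.

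\begin{definition}
Let $1\le k<K$. A \emph{grid of order $k$} is a tuple $\mathcal T=(l_1,\dots,l_{k+1},j)$ of distinct slots, with the $l_i$ low and $j$ high. For distinct $a,b\in\mathcal T$, consider the words which use each letter $x_{p_i}$ with $i\in\mathcal T\setminus\{a\}$ exactly once, use no other letter, and end with $x_{p_b}$. Let $\Theta_{ab}(m)\in\F_2$ be the sum of the coefficients of these words in the Magnus expansion of $y_{p_a}$. Put $\Theta=\Theta_{jl_{k+1}}$.

A \emph{cylinder set} is a subset of the box of the form $\bigcap_{i\in\mathcal T}\mathcal C_i$, where membership in $\mathcal C_i$ does not depend on $p_i$.
\end{definition}

\begin{lemma}\label{lem:cells}
For any marking and any grid of order $k$, the box can be partitioned into $\exp(O(Y^{k+2}))$ cylinder sets with the following property. If $m$ and $\tilde m$ lie in the same part, they have the same R\'edei matrix, and
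\[
B_{\tilde m}\equiv B_m+2^kZ\pmod{2^{k+1}}.
\]
Here $Z_{ab}=\Theta_{ab}(\tilde m)-\Theta_{ab}(m)$ for distinct $a,b\in\mathcal T$, and the other entries of $Z$ are zero.
\end{lemma}

\begin{proof}
Partition according to the following data, indexed by slots and taken modulo $2^{k+2}$.
\begin{enumerate}
\item The Magnus coefficients of each $y_{p_a}$ at all words of length at most $k+1$ in $\gamma,x_{p_1},\dots,x_{p_r}$, except those occurring in some $\Theta_{ab}$.
\item The coefficients of $\Upsilon$ and of each $c_{p_a}$ at the basis elements $T^n\prod_{i\in U}(\delta_{p_i}-1)$ of $\Lambda$ with $U\subset[r]$ and $n+|U|\le k$.
\end{enumerate}
There are $O(r^{k+2})$ data. Since $|\mathcal T|=k+2$, each of them is independent of the prime in some slot of $\mathcal T$. The parts are therefore cylinder sets.

As $k\ge1$, the data include all exponent sums. These determine $M$, and they determine the specializations of the $\Psi(y_{p_a})$ modulo $2^{k+2}$. In \eqref{eq:fox}, a word of length $n+1$ contributes a multiple of $2^n$. By \eqref{eq:B0}, the stated congruence holds for $B^0$. The data in (2) determine the specializations of $\Upsilon$ and $c$ modulo $2^{k+1}$, and the first row of $Z$ is zero. This settles the case $m\not\equiv7\pmod8$. In the other case,
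\[
c\tp B^0/(\tau-2)=c\tp\big(B^0-B^0|_{\tau=2}\big)/(\tau-2),
\]
and the right side is unaffected by adding a constant matrix to $B^0$.
\end{proof}

The functions $\Theta$ depend on the marking, whereas $\LL_m$ and $\mathfrak X_m$ do not. We are free to choose a convenient marking for each box.

\begin{proposition}\label{prop:cut}
For large $X$, each admissible box has a marking such that, for every grid of order less than $K$ and every cylinder set $\mathcal C$,
\[
\big|\E\,1_{\mathcal C}(-1)^\Theta\big|\le\exp(-e^{Y/20}).
\]
\end{proposition}

\begin{proof}
Fix $\gamma$ and the choices of $x_p,\sigma_p$. For each prime $p$ in a high interval, independently replace $(x_p,\sigma_p)$ by a Haar-random conjugate. Then choose all the lifts $y_p$ independently and Haar-randomly in their cosets of $N$.

Fix a grid of order $k$. Let $\mathbf p^0,\mathbf p^1$ be independent choices of primes for its $k+1$ low slots. For $\omega\in\{0,1\}^{k+1}$, let $\mathbf p^\omega$ take its $i$th coordinate from $\mathbf p^{\omega_i}$. Applying Cauchy--Schwarz once in each slot of the grid gives, for every $\mathcal C$,
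\begin{equation}\label{eq:box}
\big|\E\,1_{\mathcal C}(-1)^\Theta\big|^{2^{k+2}}\le\E_{\mathbf p^0,\mathbf p^1}\Big|\E_{p}\,(-1)^{\sum_\omega\Theta(\mathbf p^\omega,p)}\Big|^2,
\end{equation}
where $p$ runs over the high slot. We bound the mean of the right side over the marking.

Put $Q=8\exp(2Ke^{0.2Y})$. By Page's theorem, at most one primitive real character of conductor at most $Q$ has a real zero exceeding $1-c_0/\log Q$, where $c_0>0$ is absolute. For large $X$ its conductor has an odd prime factor, and we fix one. Discard the choices in which this prime occurs, or in which $\mathbf p^0$ and $\mathbf p^1$ share a coordinate. They have probability $O(\exp(-\frac12e^{Y/10}))$.

For a remaining choice, send to $1$ all generators of $F$ except those of the $2k+2$ chosen low primes. Reduce Magnus expansions modulo $2$ and modulo words of length greater than $k+1$. This maps $F$ onto a finite group $\Gamma$ of order $O(1)$. The sign in \eqref{eq:box} is $\varphi(y_p)$ for a function $\varphi\colon\Gamma\to\{\pm1\}$.

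Let $z=[g_1,[g_2,\dots[g_k,g_{k+1}]\dots]]$, where the $g_i$ are the generators of the primes in $\math'p^{0}$. In $\Gamma$, it equals $1$ plus the corresponding bracket of the $g_i-1$. Exactly one word of this bracket ends with $g_{k+1}$. Multiplication by $z$ therefore changes the term $\omega=0$ and no other, so $\varphi(gz)=-\varphi(g)$. Hence $\varphi$ has mean zero on $\Gamma$.

The quotient of $\Gamma$ by the image of $N$ is the Galois group of a field $L$, unramified outside $2$ and the chosen low primes. Killing the $x_p$ for high $p$ amounts to killing their inertia groups, so $L$ and the map $\Gamma\to\Gal(L/\Q)$ do not depend on the random choices. The images of the $y_p$ in $\Gamma$, for $p$ in the high slot, are independent. Each is uniform on the preimage of the Frobenius class of $p$. So the mean of $\varphi(y_p)$ over the marking is $\bar\varphi(\operatorname{Frob}_p)$, for a class function $\bar\varphi$ of mean zero on $\Gal(L/\Q)$. The mean of the inner square in \eqref{eq:box} is at most $|\E_p\bar\varphi(\operatorname{Frob}_p)|^2$ plus the reciprocal of the number of primes in the high slot.

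The quadratic subfields of $L$ are generated by square roots of products of the chosen primes. Thus $L$ is linearly disjoint from $\Q(\zeta_8)$. The field $L'=L(\zeta_8)$ has bounded degree $n'$, and its discriminant $d'$ satisfies $\log|d'|\ll e^{0.2Y}$.

We apply the effective Chebotarev theorem \cite[Theorem 1.3]{LO} to $L'$. For $\log x\ge10n'(\log|d'|)^2$, it counts the primes up to $x$ in each class with error $O(x^{\beta_0}+x\exp(-c_1\sqrt{\log x/n'}))$. Here $c_1>0$ is absolute, and the first term is present only if $\zeta_{L'}$ has an exceptional zero $\beta_0$, necessarily real and simple. By \cite[Theorem 3]{St}, such a zero comes from a quadratic subfield. Our discarding then ensures that $\beta_0\le1-c_0/\log Q$. On a high interval $\log x\ge e^{0.7Y}$, and we obtain $\E_p\bar\varphi(\operatorname{Frob}_p)\ll\exp(-e^{0.3Y})$.

The right side of \eqref{eq:box} thus has mean $O(\exp(-\frac12e^{Y/10}))$ over the marking. There are only $Y^{O(1)}$ grids, so some marking works for all of them.
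\end{proof}

Fix such a marking. For $m$ with generic R\'edei matrix $M$, let $A$ be the submatrix of $B_m$ over $R_K$ that lifts $\bar A$, and let $S$ be its Schur complement. Regard $(S,\det A)$ as an element of the group $\mathcal H=M_\rho(R_K)\times R_K^\times$. For $k\ge1$ put $\mathcal H_k=2^kM_\rho(R_K)\times(1+2^kR_K)$.

\begin{proposition}\label{prop:digits}
Let $M_0$ be generic, and let $\psi$ be a character of $\mathcal H$ which is nontrivial on $\mathcal H_1$. Then
\[
\big|\E\,1_{M=M_0}\,\psi(S,\det A)\big|\le\exp\big(O(Y^{K+1})-e^{Y/20}\big).
\]
\end{proposition}

\begin{proof}
Let $k$ be the largest integer such that $\psi$ is nontrivial on $\mathcal H_k$. By \eqref{eq:variation}, adding $2^kZ$ to $B_m$ modulo $2^{k+1}$, for a matrix $Z$ over $\F_2$, multiplies $\psi(S,\det A)$ by $(-1)^{\sum Z_{jl}W_{jl}}$. Here
\[
W_{jl}=\tc\Big(\alpha A^+_{lj}+\sum_{a,b}\alpha_{ab}\hat u_a(j)\hat v_b(l)\Big),
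\]
the elements $\alpha,\alpha_{ab}\in\bar R$ are not all zero, and $A^+,\hat u_a,\hat v_b$ are those of $\bar B$. We shall find a grid of order $k$ on which the only nonzero off-diagonal entry of $W$ is $W_{jl_{k+1}}$.

Row $j$ of $W$ is $\tc(\mathbf v_j)$ and column $l$ is $\tc(\mathbf u_l)$, where
\[
\mathbf v_j=\alpha A^+e_j+\sum_{a,b}\alpha_{ab}\hat u_a(j)\hat v_b,\qquad
\mathbf u_l=\alpha(A^+)\tp e_l+\sum_{a,b}\alpha_{ab}\hat v_b(l)\hat u_a.
\]
Any boundedly many of the $\mathbf v_j$, and of the $\mathbf u_l$ with $l\ne1$, lie in $V_J$ and $U_J$ for one set $J$ with $|J|\le w$. By genericity and Fourier inversion, their $\F_2$-span in $V_J\oplus U_J$ has the following property: every linear form on it equals $(v,u)\mapsto\tc(v+u)(i)$ for a positive proportion of the slots $i$ in each test set.

Some $\mathbf v_{j_0}$ is nonzero. Indeed, if $\alpha\ne0$ take any $j_0\in I$, and otherwise take $j_0=a$ with some $\alpha_{ab}\ne0$. Choose a low slot $l_{k+1}$ with $W_{j_0l_{k+1}}=1$. Next choose further low slots $l_1,\dots,l_k$ one at a time, realizing the zero form at each step, so that
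\[
W_{j_0l_i}=0\quad(i\le k),\qquad W_{l_il_{i'}}=0\quad(i\ne i',\ i,i'\le k+1).
\]
The coordinate $j_0$ shows that $\mathbf u_{l_{k+1}}$ is not in the span of $\mathbf u_{l_1},\dots,\mathbf u_{l_k}$. So there is a linear form which is $1$ on $(0,\mathbf u_{l_{k+1}})$, and which vanishes on the other $(0,\mathbf u_{l_i})$ and on all the $(\mathbf v_{l_i},0)$. A high slot $j$ realizing this form completes the grid.

By Lemma~\ref{lem:cells}, the function $1_{M=M_0}\psi(S,\det A)(-1)^\Theta$ is constant on each part of the partition for this grid. Apply Proposition~\ref{prop:cut} to each part and sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Integrality follows from Proposition~\ref{prop:B}. Fix an admissible box, and let $\pi$ be the proportion of its elements that fail $(*)$. By Lemma~\ref{lem:redei} and Proposition~\ref{prop:generic}, $M$ satisfies $(*)$ and is generic outside an event of probability $\pi+o(1)$.

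There are $2^{O(Y^2)}$ R\'edei matrices, and $|\mathcal H|=2^{O(Y^2)}$. By Proposition~\ref{prop:digits} and Fourier inversion, replacing $(S,\det A)$ by a uniformly random lift of $(\bar S,\det\bar A)$ whenever $M$ is generic changes the joint law of $(M,S,\det A)$ by $o(1)$. By Lemma~\ref{lem:nu}(1), the law of $(\coker B_m,\det B_m)$ over $R_K$ is therefore within $O(\pi)+o(1)$ of the average of $\nu(\bar B)$. By Lemma~\ref{lem:redei} and Proposition~\ref{prop:mod2}, that average is within $O(\pi)+o(1)$ of $\nu_K$.

Now average over the boxes in the given class modulo $8$, using Lemma~\ref{lem:boxes}. Proposition~\ref{prop:B} identifies the determinant and the cokernel. The fixed unit $t/(\tau-2)$ is harmless, since multiplying $\det H_n$ by a unit preserves its law. Every open ideal of $R$ contains $(2^K,\tau^K)$ for some $K$, so we are done.
\end{proof}

Theorem~\ref{thm:zeros} follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:eigen}.

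\section{Examples}\label{sec:examples}

Since Theorem~\ref{thm:main} describes the whole function, it gives the limiting law of any continuous statistic of $\LL_m$.

\begin{example}[Class numbers]
Let $m>3$ with $m\not\equiv7\pmod 8$, and let $h$ be the class number of $\Q(\sqrt{-m})$. Then $L_2(0,\chi_m)$ equals $2h$ if $m\equiv3\pmod8$, and equals $h$ otherwise. By genus theory, in both cases
\[
\LL_m(0)=h/|\operatorname{Cl}[2]|.
\]
So this integer is distributed in $\Z_2$ like the determinant of a large Haar-random matrix. The valuation of that determinant has the Cohen--Lenstra law. Scaling a row shows that its unit part is uniform and independent of the valuation. This proves Corollary~\ref{cor:class}. For instance, the odd part of $h$ is $3$ modulo $4$ for half of these fields.
\end{example}

\begin{example}[Zeros]
The limiting probabilities that $L_2(s,\chi_m)$ has $0$, $1$, $2$ or $3$ nontrivial zeros in its disc are approximately $0.2888$, $0.2888$, $0.1925$ and $0.1100$. The relative positions of the zeros follow the limiting eigenvalue process studied in \cite{SVP}.

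Now fix $s_0\ne0$ in the disc. In the proof of Lemma~\ref{lem:nu}(3), taken over $R$, the entries of $S$ evaluated at $t=2s_0$ are independent and have no atoms. So the limiting function almost surely does not vanish there. Vanishing is a closed condition, and hence $L_2(s_0,\chi_m)\ne0$ for almost all $m$. This includes the integers $s_0\ge2$, where no interpolation formula is available.
\end{example}

\begin{example}[Two special values]
For $m\not\equiv7\pmod8$ we have $\LL_m(-2)=2^{-r}(1-2\chi_m(2))L(-1,\chi_m)$. The map $f\mapsto(f(0),f(-2))$ sends Haar measure on $R$ to Haar measure on the pairs in $\Z_2^2$ that agree modulo $2$. So the normalized class number of $\Q(\sqrt{-m})$ and the normalized value $L(-1,\chi_m)$ are jointly distributed like the determinants of two independent Haar-random lifts of one large uniformly random matrix over $\F_2$.
\end{example}

\end{document}
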